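\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{}
\numberwithin{equation}{section}
\newenvironment{restate}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\lcm}{lcm}

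\begin{document}

\title{On Siegel's theorem for infinite sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Siegel's finiteness theorem for integral points on curves of positive genus remains true when a suitable set of primes of density one is inverted. One set serves for all such curves over all number fields. In genus zero, no set of positive upper density has this property, but some infinite sets do.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By the theorem of Siegel, as extended by Mahler and Lang, an affine curve of positive genus over a number field has finitely many $S$-integral points whenever $S$ is a finite set of primes. The same holds in genus zero if there are at least three points at infinity. If $S$ is the set of all primes, then finiteness holds in genus $>1$ by Faltings' theorem \cite{Fal}, and it fails for every elliptic curve of positive rank. This raises the question of how large $S$ can be before Siegel's theorem breaks down.

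The known quantitative forms of the theorem do not answer this question. The bounds for the number of points in \cite{Sil87} and \cite{GS} are exponential in $\#S$, and the bounds for their heights, such as those derived from \cite{GY}, grow with both $\#S$ and the largest prime of $S$. In \cite{Tij}, Tijdeman constructed an infinite set of primes such that the gaps between consecutive integers composed of them tend to infinity, but this set is very thin. The closest earlier work is Poonen's \cite{Poo}. For certain elliptic curves of rank one over $\Q$, he controls the $S$-integral points for sets $S$ of density one; see also \cite{PS} and \cite{EE}. In rank one, almost every point is a multiple of $\ell P$, where $P$ is a generator and $\ell$ is prime, so it is enough to withhold from $S$ one prime for each $\ell$. In higher rank, a positive proportion of the points are not multiples of any smaller point, and this argument is not available.

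Here we treat curves of arbitrary rank over arbitrary number fields.

\begin{definition}\label{def:main}
For a set $S$ of prime numbers, let $\pi_S(X)$ be the number of its elements up to $X$, and let $\pi(X)$ be the number of all primes up to $X$. The \textit{density} and the \textit{upper density} of $S$ are the limit and the upper limit of $\pi_S(X)/\pi(X)$. For a number field $K$, put $\OO_{K,S}:=\OO_K[1/p : p\in S]$. By a \textit{curve} we mean a smooth projective geometrically integral curve. Given a curve $C/K$ and a nonconstant function $f\in K(C)$, put
\[
 C(f,S):=\{P\in C(K) : f(P)\in \OO_{K,S}\}.
\]
\end{definition}

\begin{restate}{Theorem \ref{thm:main}}
There is a set $S$ of prime numbers of density $1$ with the following property. For every number field $K$, every curve $C/K$ of positive genus, every nonconstant $f\in K(C)$, and every finite set $S_1$ of primes, the set $C(f,S\cup S_1)$ is finite.
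\end{restate}

For a single curve, we can arrange that no new points appear at all.

\begin{corollary}
Let $A$ and $B$ be integers with $4A^3+27B^2\neq0$. There is a set $S$ of primes of density $1$ such that every solution of $y^2=x^3+Ax+B$ in $\Z[1/p:p\in S]$ is a solution in $\Z$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $f=x$, and remove from $S$ the primes in the denominators of the finitely many solutions.
\end{proof}

The main new ingredient is the following estimate. It says that a coordinate of a rational point is seldom a product of boundedly many powers of small numbers, even when the exponents are allowed to vary.

\begin{restate}{Proposition \ref{prop:key2}}
Let $L\subset\CC$ be a number field, and let $E/L$ be an elliptic curve in Weierstrass form. Fix $n\geq1$ and $\varepsilon>0$. For $\gamma\in\CC^*$ and $B\geq3$, the number of points $Q\in E(L)$ such that $h(x(Q))\leq B$ and
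\[
 x(Q)=\gamma\,\alpha_1^{e_1}\cdots\alpha_n^{e_n}
\]
for some $\alpha_i\in L^*$ and $e_i\in\Z$ with $h(\alpha_i)\leq\log B$ and $|e_i|\leq B$ is $O(B^\varepsilon)$. The implied constant does not depend on $\gamma$.
\end{restate}

The restriction to positive genus in Theorem \ref{thm:main} is necessary. By the theorem of Green and Tao, Siegel's theorem fails in genus zero for every set of positive upper density, however many points are removed from the line (Proposition \ref{prop:GT}). It does hold for some infinite sets.

\begin{restate}{Theorem \ref{thm:zero}}
Every set of primes of positive upper density contains an infinite subset $S$ with the following property. Let $C$ be a curve over a number field $K$, and let $f\in K(C)$ be nonconstant. If $C$ has positive genus, or if $f$ has at least three distinct poles over $\overline{\Q}$, then $C(f,S)$ is finite.
\end{restate}

Theorem \ref{thm:main} would be much easier given the $abc$ conjecture over number fields, which forces the denominator of a point to have a large radical. A proof of that conjecture has been announced by OpenAI and is used in \cite{BB}. We do not use it; all our results are unconditional. Our construction of $S$ is probabilistic, and we do not claim that $S$ is computable.

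Let us outline the proof of Theorem \ref{thm:main}. We must find a set $T$ of primes of density zero which meets the denominators of all but finitely many points of an elliptic curve. A random set of small density meets most denominators that have many prime factors. For each denominator that it misses, we add one prime to $T$, so we need to know that few are missed. If a denominator has $j$ prime factors, then one of them accounts for about a fraction $1/j$ of the height of the point. Proposition \ref{prop:key1} shows that each prime plays this role for at most $j^{O(1)}$ points, while the chance of missing such a denominator decreases exponentially in $j$. This disposes of large $j$. For bounded $j$, linear forms in logarithms reduce the problem to Proposition \ref{prop:key2}, which we prove by the point-counting strategy of Pila and Zannier \cite{PZ}. The general theorems that we quote for these steps are stated in Section \ref{sec:tools}.

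\medskip
\noindent\textbf{Notation.}
All number fields lie in a fixed algebraic closure $\overline{\Q}\subset\CC$, and $h$ is the absolute logarithmic Weil height. For a place $v$ of a number field $L$, the absolute value $\|\cdot\|_v$ on $L_v$ is normalized so that the product formula holds and $h(\xi)=\sum_v\log^+\|\xi\|_v$. We write $N(v)$ for the order of the residue field if $v$ is finite, and put $N(v):=2$ otherwise. The letter $c$ denotes positive constants, not always the same.

\section{Reduction to the Legendre form}\label{sec:setup}

\begin{definition}\label{def:datum}
A \textit{Legendre triple} $(L,E,S_0)$ consists of a number field $L$, an elliptic curve $E: y^2=x(x-1)(x-a)$ over $L$, and a finite set $S_0$ of primes such that $R:=\OO_{L,S_0}$ is a principal ideal domain in which $2$, $a$ and $a-1$ are units. A \textit{good place} is a finite place of $L$ not above $S_0$.

Let $\cQ$ be the set of $Q\in E(L)$ with $2Q\neq O$. For $Q\in\cQ$, let $\Sigma(Q)$ be the set of prime numbers lying below a good place at which $x(Q)$ or $1-x(Q)$ is not a unit.
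\end{definition}

\begin{lemma}\label{lem:reduce}
Let $C/K$ be a curve of genus $1$, let $f\in K(C)$ be nonconstant, and let $S_1$ be a finite set of primes. There are a Legendre triple $(L,E,S_0)$ with $K\subset L$ and an isomorphism $C_L\cong E$ such that, for every set $S$ of primes, each point of $C(f,S\cup S_1)$ has the form $2Q$ with $Q\in\cQ$ and $\Sigma(Q)\subset S$.
\end{lemma}

\begin{proof}
Over a finite extension $K'$ of $K$, identify $C$ with a Legendre curve $E$ whose origin is a pole of $f$. As $E(K')$ is finitely generated, there is a number field $L\supset K'$ with $E(K')\subset 2E(L)$. Choose $S_0\supset S_1$ so that $(L,E,S_0)$ is a Legendre triple. After enlarging $S_0$, the function $1/f$ is regular near the zero section of the Weierstrass model over $R$, and vanishes along it.

Let $P=2Q$ belong to $C(f,S\cup S_1)$. Then $P\neq O$, so $Q\in\cQ$. If $p\in\Sigma(Q)$, then $x(Q)$ reduces to $0$, $1$ or $\infty$ at a good place $v$ above $p$. Thus $P$ reduces to $O$, and $f(P)$ is not integral at $v$. Hence $p\in S$.
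\end{proof}

Until Theorem \ref{thm:main}, we fix a Legendre triple, and constants may depend on it. Let $d:=[L:\Q]$, and let $r$ be the rank of $E(L)$. For $Q\neq O$, put
\[
 \mu_v(Q):=\log^+\|x(Q)\|_v,\qquad h(Q):=h(x(Q))=\sum_v\mu_v(Q),
\]
and put $h(O):=0$. We normalize the canonical height so that $|\hat h-h|\leq c_0$ on $E(\overline{\Q})$. Then
\begin{equation}\label{eq:count}
 \#\{Q\in E(L):h(Q)\leq B\}\ll B^{r/2}\qquad(B\geq1).
\end{equation}

\begin{definition}\label{def:gens}
Fix generators $u_1,\dots,u_s$ of $R^*$. For each maximal ideal $\fp$ of $R$, fix a generator $\varpi_\fp$ with $h(\varpi_\fp)\ll\log N\fp$. To find one, multiply $\fp\cap\OO_L$ by one of finitely many fixed ideals supported above $S_0$ to make it principal, and balance the archimedean absolute values of a generator by a unit. Every $\xi\in L^*$ can be written as
\begin{equation}\label{eq:factor}
 \xi=u_1^{a_1}\cdots u_s^{a_s}\prod_\fp\varpi_\fp^{\ord_\fp\xi},
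 \qquad\text{with all exponents }\ll 1+h(\xi).
\end{equation}
Indeed, $\sum_\fp|\ord_\fp\xi|\log N\fp\leq 2d\,h(\xi)$. So the quotient of $\xi$ by the product over $\fp$ is an element of $R^*$ of height $\ll h(\xi)$, and Dirichlet's unit theorem bounds the $a_i$.
\end{definition}

\section{Two Key Propositions}\label{sec:key}

For an integer $j\geq1$ and a good place $v$, we call a point $Q\neq O$ of $E(L)$ \textit{$j$-close at $v$} if $\mu_v(Q)\geq h(Q)/j$. The first proposition follows the lines of the quantitative proofs of Siegel's theorem in \cite{Sil87} and \cite{GS}. What matters for us is that the bound is polynomial in $j$ and independent of $v$.

\begin{proposition}\label{prop:key1}
The number of points that are $j$-close at $v$ is $\ll j^{r/2+2}$, uniformly in $j$ and $v$.
\end{proposition}

\begin{proof}
We first show that for $H\geq1$, there are $\ll j^{r/2}$ such points with $H\leq h(Q)<2H$. If $H<2c_0j$, this follows from \eqref{eq:count}. Suppose that $H\geq2c_0j$. The points with $\mu_v\geq H/j$, together with $O$, form a subgroup of $E(L)$, cut out by a term of the filtration of the formal group. Its nonzero elements have $\hat h\geq H/2j$, and the points to be counted are elements with $\hat h\leq3H$. A packing argument in $E(L)\otimes\R$ gives the bound.

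It follows that for any fixed $c_1$, there are $\ll j^{r/2+1}$ points that are $j$-close at $v$ and have $h(Q)\leq \exp(c_1j)$. It remains to count those with $h(Q)>\exp(c_1j)$, where $c_1$ is a large constant.

Let $m$ be the power of $2$ with $24j\leq m^2<96j$. Choose $\ll m^r$ representatives of $E(L)/mE(L)$, each of canonical height $\ll m^2$, and write $Q=mQ_1+Q_2$ with $Q_2$ a representative. For a constant $c_2$, we have
\begin{equation}\label{eq:heights}
 h(Q_1)\leq 2m^{-2}h(Q)+c_2,\qquad h(Q)\leq 2m^2\big(h(Q_1)+c_2\big).
\end{equation}

Write $\ord_vx(Q)=-2e$, and let $\mathfrak m_v$ be the maximal ideal of the valuation ring $\OO_v$ of $L_v$. Then $Q$ lies in the kernel of $E(L_v)\to E(\OO_v/\mathfrak m_v^e)$. This kernel is a pro-$p$ group with $p$ odd, so it contains a point $Q'$ with $mQ'=Q$. Put $W:=Q_1-Q'\in E(L_v)$. Since $mW=-Q_2$, the point $W$ is algebraic of degree at most $m^2$ over $L$, and $h(W)=O(1)$.

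The points $Q_1$ and $W$ are congruent modulo $\mathfrak m_v^e$, and $x$ extends to a morphism from the Weierstrass model to $\PP^1$ over $\OO_v$. Choose $\xi\in\{x,1/x\}$ with $\xi(W)\in\OO_v$. If $c_1$ is large enough, then \eqref{eq:heights} gives
\[
 -\log\|\xi(Q_1)-\xi(W)\|_v\ \geq\ \frac{\mu_v(Q)}2\ \geq\ \frac{h(Q)}{2j}\ \geq\ 3h(Q_1),
\]
and it also shows that $h(Q_1)=h(\xi(Q_1))$ exceeds the threshold of Theorem \ref{thm:roth} for $\alpha=\xi(W)$ and $n=m^2$. So for given $Q_2$, $W$ and $\xi$, there are $\ll m^2$ possibilities for $Q_1$. There are $\ll m^r$ choices of $Q_2$, and at most $m^2$ choices of $W$ for each. The total is $\ll m^{r+4}\ll j^{r/2+2}$.
\end{proof}

\begin{proposition}\label{prop:key2}
Let $L\subset\CC$ be a number field, and let $E/L$ be an elliptic curve in Weierstrass form. Fix $n\geq1$ and $\varepsilon>0$. For $\gamma\in\CC^*$ and $B\geq3$, the number of points $Q\in E(L)$ such that $h(x(Q))\leq B$ and
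\begin{equation}\label{eq:product}
 x(Q)=\gamma\,\alpha_1^{e_1}\cdots\alpha_n^{e_n}
\end{equation}
for some $\alpha_i\in L^*$ and $e_i\in\Z$ with $h(\alpha_i)\leq\log B$ and $|e_i|\leq B$ is $O(B^\varepsilon)$. The implied constant does not depend on $\gamma$.
\end{proposition}

\begin{proof}
Write $E(\CC)=\CC/\Lambda$, let $\phi$ be the elliptic function corresponding to $x$, and let $\mathcal F$ be a closed fundamental parallelogram. Let $\omega_1,\dots,\omega_l$ consist of a basis of $\Lambda$ and elliptic logarithms of a set of generators of $E(L)$. Let $\beta_1,\dots,\beta_d$ be a basis of $L/\Q$, and let $\Log:\CC^*\to\CC$ be the principal logarithm.

For $g\in\CC$, let $Z_g$ be the set of pairs $(y,w)$, where
\[
 y=\big((m_k),(q_{ik}),(e_i),b\big)\in\R^l\times\R^{nd}\times\R^n\times\R
 \quad\text{and}\quad w\in\mathcal F,
\]
satisfying the following conditions: $w=\sum_km_k\omega_k$, the numbers $\phi(w)$ and $\alpha_i:=\sum_kq_{ik}\beta_k$ lie in $\CC^*$, and
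\begin{equation}\label{eq:log}
 \Log\phi(w)=g+\sum_{i=1}^ne_i\Log\alpha_i+2\pi\sqrt{-1}\,b.
\end{equation}
The function $\Log$ and the restriction of $\phi$ to $\mathcal F$ are definable in $\R_{\mathrm{an},\exp}$. Hence the sets $Z_g$ form a definable family.

Put $g:=\Log\gamma$, and let $Q$ be a point to be counted. Its elliptic logarithm $w\in\mathcal F$ is an integral combination of the $\omega_k$ with coefficients $\ll B^{1/2}$. The coordinates $q_{ik}$ of the $\alpha_i$ are rational numbers with $h(q_{ik})\ll\log B$. By \eqref{eq:product}, equation \eqref{eq:log} holds for an integer $b\ll B$. Thus $Q$ gives a point $(y,w)\in Z_g$ in which $y$ is rational with numerators and denominators at most $B^c$, and distinct points $Q$ give distinct values of $w$. By Theorem \ref{thm:HP}, applied with $\varepsilon/c$, it suffices to show that $Z_g$ contains no continuous definable path on which $y$ is semialgebraic and $w$ is nonconstant.

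Suppose that such a path exists. On a suitable open subinterval, the coordinates of $y$ are real analytic algebraic functions of the parameter, $w$ is nonconstant, and the logarithms in \eqref{eq:log} are continuous. The functions $w$, $\alpha_i$, $e_i$ and $b$ are then branches of algebraic functions. So we may regard them as meromorphic functions on a connected compact Riemann surface $\mathcal X$. By the identity theorem,
\begin{equation}\label{eq:identity}
 \phi(w)=\exp\Big(g+\sum_ie_i\log\alpha_i+2\pi\sqrt{-1}\,b\Big)
\end{equation}
on a disc in $\mathcal X$, for suitable holomorphic branches $\log\alpha_i$.

Let $\mathcal X^\circ$ be the complement in $\mathcal X$ of the zeros of the $\alpha_i$ and the poles of $w$, $\alpha_i$, $e_i$ and $b$. The right side of \eqref{eq:identity} continues to a holomorphic function on the universal cover of $\mathcal X^\circ$. Hence $\phi\circ w$ has no pole on $\mathcal X^\circ$. But $w:\mathcal X\to\PP^1(\CC)$ is surjective and $\mathcal X\setminus\mathcal X^\circ$ is finite. So $w(\mathcal X^\circ)$ contains a point of $\Lambda$, which is a pole of $\phi$. This is a contradiction.
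\end{proof}

\section{The Curves of Positive Genus}\label{sec:positive}

\subsection{Points with small prime factors}

\begin{definition}\label{def:Y}
Let $Y$ be a large real number, and put
\[
 z:=\exp\big((\log Y)^{1/2}\big),\qquad \kappa:=(\log Y)^{1/4}.
\]
We assume in particular that $z>\max S_0$. Let $\cQ_Y$ be the set of $Q\in\cQ$ such that $\Sigma(Q)$ is nonempty and its largest element lies in $(Y/2,Y]$. For $Q\in\cQ_Y$, put
\[
 k(Q):=\#\Sigma(Q),\qquad j(Q):=\#\big(\Sigma(Q)\cap(z,Y]\big).
\]
A place of $L$ is \textit{small} if it is archimedean or lies above a prime $p\leq z$.
\end{definition}

\begin{lemma}\label{lem:baker}
Let $Y$ be large, and let $Q\in\cQ_Y$ have $k(Q)\leq\kappa$. Then $h(Q)\leq Y^{d+1}$, and $\big|\log\|x(Q)\|_v\big|\leq z^{d+2}$ for every small place $v$.
\end{lemma}

\begin{proof}
Put $t:=x(Q)$. By \eqref{eq:factor}, both $1-t$ and $(t-1)/t$ are products of powers of $n\leq s+d\kappa$ numbers of height $\ll\log Y$, with exponents at most $B:=c(1+h(Q))$. For large $Y$, we have $(c\log Y)^n\leq z$. Applying Theorem \ref{thm:baker} to $t=1-(1-t)$ and to $1/t=1-(t-1)/t$, we get
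\begin{equation}\label{eq:local}
 \big|\log\|t\|_v\big|\leq N(v)\,z\log B\qquad\text{for every place }v.
\end{equation}
There are $O(\kappa)$ places with $\|t\|_v\neq1$, and they have $N(v)\leq Y^d$. So $h(Q)\ll\kappa Y^dz\log B$, which implies $h(Q)\leq Y^{d+1}$. Then $\log B\ll\log Y$, and the second assertion follows from \eqref{eq:local}.
\end{proof}

\begin{lemma}\label{lem:counts}
There is a constant $c_3$ such that the following hold for all large $Y$.
\begin{enumerate}
\item For every $k\geq1$, at most $c_3k^{c_3}\pi(Y)$ points of $\cQ_Y$ have $k(Q)=k$.
\item For every $j\geq1$, at most $c_3j^{c_3}\pi(Y)$ points of $\cQ_Y$ have $k(Q)\leq\kappa$ and $j(Q)=j$.
\item For each fixed $J$, only $O_J(Y^{1/2})$ points of $\cQ_Y$ have $k(Q)\leq\kappa$ and $j(Q)\leq J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a fixed place $v$, Siegel's approximation theorem \cite[Theorem IX.3.1]{AEC} says that $\mu_v(Q)/h(Q)\to0$ as $h(Q)\to\infty$. So for all but finitely many $Q$, the good places contribute at least half of $h(Q)$. At most $d\,k(Q)$ good places contribute at all, so $Q$ is $2d\,k(Q)$-close at one of them. There are at most $d\,\pi(Y)$ places above the primes up to $Y$, and we apply Proposition \ref{prop:key1} to each of the good ones.

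(2) By Lemma \ref{lem:baker}, the small places contribute at most $z^{d+3}$ to $h(Q)$. By \eqref{eq:count}, only $Y^{o(1)}$ points have $h(Q)\leq2z^{d+3}$. Each of the other points is $2dj$-close at a place above a prime in $(z,Y]$, and we conclude as in (1).

(3) Factor $x(Q)$ as in \eqref{eq:factor}, and let $\gamma$ be the product of the factors $\varpi_\fp^{\ord_\fp x(Q)}$ with $\fp$ small. At most $d\kappa$ of these factors have a nonzero exponent. For each, there are at most $dz$ choices of $\fp$, and Lemma \ref{lem:baker} bounds the exponent by $z^{d+3}$ in absolute value. So the number of possible $\gamma$ is at most
\[
 \big(1+3dz^{d+4}\big)^{d\kappa}=\exp\big(O((\log Y)^{3/4})\big)\ll Y^{1/4}.
\]
The quotient $x(Q)/\gamma$ is a product of $n:=s+dJ$ powers as in \eqref{eq:product}, some of which may be trivial. By Lemma \ref{lem:baker} and \eqref{eq:factor}, the conditions of Proposition \ref{prop:key2} hold with $B=Y^c$. Taking $\varepsilon=1/4c$, we find $O_J(Y^{1/4})$ points for each $\gamma$.
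\end{proof}

\subsection{The construction of the set of primes}

Let us say that a set $T$ of primes \textit{covers} a Legendre triple if, for every $X$, all but finitely many $Q\in\cQ$ have an element of $T$ larger than $X$ in $\Sigma(Q)$. This property is unaffected by removing finitely many primes from $T$. The next proof is an instance of the alteration method; see \cite{AS}.

\begin{proposition}\label{prop:cover}
For every $\varepsilon>0$, the triple $(L,E,S_0)$ is covered by a set of upper density at most $\varepsilon$.
\end{proposition}

\begin{proof}
We may assume that $\varepsilon<1$. Put $\theta:=\varepsilon/17$, and choose $J\geq1$ such that
\begin{equation}\label{eq:J}
 \sum_{j>J}c_3j^{c_3}(1-\theta)^j\leq\theta.
\end{equation}
Let $Y=2^i$ with $i$ large, so that $\kappa\leq i$. Partition $\cQ_Y$ into
\begin{align*}
 \cA_Y&:=\{Q: k(Q)>\kappa\},\\
 \cB_Y&:=\{Q: k(Q)\leq\kappa,\ j(Q)>J\},\\
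 \cC_Y&:=\{Q: k(Q)\leq\kappa,\ j(Q)\leq J\}.
\end{align*}
By Lemma \ref{lem:counts}, $\#\cC_Y\leq\theta\,\pi(Y)$, and $\#\cB_Y\leq i^A\pi(Y)$ for a constant $A$.

Call a prime $p\in(z,Y]$ \textit{heavy for $Y$} if it lies in $\Sigma(Q)$ for more than $i^{-A-3}\pi(Y)$ points $Q\in\cB_Y$. Counting the pairs $(p,Q)$ shows that at most $i^{2A+4}$ primes are heavy for $Y$. If a prime $p\leq X$ is heavy for $Y$, then $z<X$, so $i\ll(\log X)^2$. Therefore the set $T_1$ of primes that are heavy for some $Y$ has $\pi_{T_1}(X)\ll(\log X)^{4A+10}$, and its density is zero.

Let $T_0$ be a random set containing each prime independently with probability $\theta$. It has density $\theta$ almost surely.

Let $\cA_Y'$ be the set of $Q\in\cA_Y$ for which $\Sigma(Q)$ contains no element of $T_0$ larger than $\kappa/2$. For $Q\in\cA_Y$, at least half of the elements of $\Sigma(Q)$ exceed $\kappa/2$. By Lemma \ref{lem:counts}(1), the expectation of $\#\cA_Y'$ is at most
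\[
 \pi(Y)\sum_{k>\kappa}c_3k^{c_3}(1-\theta)^{k/2}\leq i^{-2}\pi(Y)
\]
for large $i$. By Markov's inequality, $\#\cA_Y'>\theta\,\pi(Y)$ with probability at most $\theta^{-1}i^{-2}$.

Let $\cB_Y'$ be the set of $Q\in\cB_Y$ for which $\Sigma(Q)\cap(z,Y]$ contains no prime that is heavy for $Y$ and no element of $T_0$. By Lemma \ref{lem:counts}(2) and \eqref{eq:J}, the expectation of $\#\cB_Y'$ is at most $\theta\,\pi(Y)$. The events $Q\in\cB_Y'$ and $Q^*\in\cB_Y'$ are independent unless $\Sigma(Q)$ and $\Sigma(Q^*)$ share a prime in $(z,Y]$. If $\Sigma(Q)$ has no heavy prime, this happens for at most $\kappa\,i^{-A-3}\pi(Y)$ points $Q^*\in\cB_Y$. So the variance of $\#\cB_Y'$ is at most
\[
 i^A\pi(Y)\cdot\kappa\,i^{-A-3}\pi(Y)\leq i^{-2}\pi(Y)^2.
\]
By Chebyshev's inequality, $\#\cB_Y'>2\theta\,\pi(Y)$ with probability at most $\theta^{-2}i^{-2}$.

By the Borel--Cantelli lemma, we can fix a set $T_0$ of density $\theta$ and an integer $i_0$ such that $\#(\cA_Y'\cup\cB_Y'\cup\cC_Y)\leq4\theta\,\pi(Y)$ for all $i\geq i_0$. Let $T_2$ consist of the primes $\max\Sigma(Q)$, where $Q$ runs over these sets. Then $T_2$ has at most $4\theta\,\pi(Y)$ elements in each interval $(Y/2,Y]$. Since $\sum_{2^i<2X}\pi(2^i)\leq(4+o(1))\pi(X)$, its upper density is at most $16\theta$.

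The set $T:=T_0\cup T_1\cup T_2$ has upper density at most $\varepsilon$. For $i\geq i_0$ and $Q\in\cQ_Y$, the set $\Sigma(Q)$ contains an element of $T$ larger than $\kappa/2$, and $\kappa\to\infty$ with $i$. By Siegel's theorem, only finitely many $Q\in\cQ$ have $\Sigma(Q)$ inside a given finite set. Hence $T$ covers the triple.
\end{proof}

\begin{theorem}\label{thm:main}
There is a set $S$ of prime numbers of density $1$ with the following property. For every number field $K$, every curve $C/K$ of positive genus, every nonconstant $f\in K(C)$, and every finite set $S_1$ of primes, the set $C(f,S\cup S_1)$ is finite.
\end{theorem}

\begin{proof}
There are countably many Legendre triples. Enumerate them, and let $\cQ^{(1)},\cQ^{(2)},\dots$ be the corresponding sets of points, regarded as disjoint. By Proposition \ref{prop:cover}, for each $n$ there is a set $V_n$ of upper density less than $2^{-n}$ which covers the first $n$ triples. After removing finitely many primes from it, we may assume that
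\[
 V_n\subset(n,\infty)\quad\text{and}\quad \pi_{V_n}(X)\leq2^{-n}\pi(X)\ \text{ for all }X.
\]
The set $F_n:=\{Q\in\cQ^{(1)}\cup\dots\cup\cQ^{(n)}:\Sigma(Q)\cap V_n=\emptyset\}$ is finite. Put
\[
 V_n':=V_n\cap\bigcup_{Q\in F_{n+1}}\Sigma(Q),\qquad T:=\bigcup_{n\geq1}V_n'.
\]
Each $V_n'$ is finite. So $\pi_T(X)\leq O_N(1)+2^{-N}\pi(X)$ for every $N$, and $T$ has density zero.

Let $Q\in\cQ^{(i)}\setminus F_i$. Then $\Sigma(Q)$ meets $V_i$. As $\Sigma(Q)$ is finite, there is a largest $n\geq i$ for which it meets $V_n$. Then $Q\in F_{n+1}$, and so $\Sigma(Q)$ meets $V_n'$. Thus, for every Legendre triple, $\Sigma(Q)$ meets $T$ for all but finitely many $Q$.

Let $S$ be the set of primes outside $T$. For curves of genus $1$, the theorem now follows from Lemma \ref{lem:reduce}. For curves of genus $>1$, it follows from Faltings' theorem.
\end{proof}

\section{The Curves of Genus Zero}\label{sec:zero}

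\begin{proposition}\label{prop:GT}
Let $a_1,\dots,a_n$ be distinct integers with $n\geq3$, and let $f(t):=\sum_i(t-a_i)^{-1}$ on $\PP^1/\Q$. If $S$ has positive upper density, then $\PP^1(f,S)$ is infinite.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.2]{GT}, a set of primes of positive upper density contains infinitely many arithmetic progressions of each length. So there are infinitely many pairs $(u,v)$ of positive integers with $u+kv\in S$ for all integers $k$ with $|k|\leq\max_i|a_i|$. These pairs are coprime, so the fractions $u/v$ are distinct. Finally, $f(u/v)=\sum_iv/(u-a_iv)$ lies in $\OO_{\Q,S}$.
\end{proof}

For the positive result, we sieve modulo integers whose unit groups have small exponent. Such moduli go back to \cite{EPS}, and are applied to exponential equations in \cite{BH}. The solutions that escape the sieve lie on finitely many twists of Fermat curves, and are handled by Faltings' theorem as in \cite{DG}.

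\begin{lemma}\label{lem:moduli}
Let $L/\Q$ be a finite Galois extension, let $S_0$ be a finite set of primes, and let $\varepsilon>0$. There are finite sets $\cL$ of primes $\ell\geq11$, outside $S_0$ and split completely in $L$, such that $D:=\prod_{\ell\in\cL}\ell$ is arbitrarily large and $\lambda:=\lcm\{\ell-1:\ell\in\cL\}$ is at most $D^\varepsilon$.
\end{lemma}

\begin{proof}
Choose $N\geq10$ with $[L:\Q]\,\varphi(N)/N<\varepsilon/2$. Let $\cL$ consist of the primes $\ell\leq X$ outside $S_0$ that split completely in $L(\zeta_N)$. As $X\to\infty$, the Chebotarev density theorem gives $\log D\geq(1+o(1))X/([L:\Q]\varphi(N))$. On the other hand, $\lambda$ divides $N\lcm(1,2,\dots,\lfloor X/N\rfloor)$, so $\log\lambda\leq(1+o(1))X/N$.
\end{proof}

For a number field $L$ and a finite set $S_0$ of primes, let $\cE(L,S_0)$ be the set of primes $p\notin S_0$ with the following property: for some $t\in L$, the numbers $t$ and $1-t$ are units of $\OO_{L,S_0\cup\{p\}}$, but are not both units of $\OO_{L,S_0}$.

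\begin{proposition}\label{prop:oneprime}
The set $\cE(L,S_0)$ has density zero.
\end{proposition}

\begin{proof}
Enlarging $L$ and $S_0$ removes only finitely many primes from $\cE(L,S_0)$. So we may assume that $L/\Q$ is Galois of degree $d$ and unramified outside $S_0$, and that $\OO_{M,S_0}$ is a principal ideal domain for every subfield $M$ of $L$. Let $\Gamma:=\OO_{L,S_0}^*$ be generated by $s$ elements. Take $\cL$, $D$ and $\lambda$ from Lemma \ref{lem:moduli}, with $\varepsilon:=1/(12(2s+d))$.

Let $p\in\cE(L,S_0)$ be prime to $D$, and let $t$ be as in the definition. Let $M$ be the decomposition field of a prime of $L$ above $p$. The prime $\fp$ of $M$ below it has norm $p$. Let $\varpi$ generate $\fp\OO_{M,S_0}$. As $\sigma$ runs over the embeddings $M\to L$, the elements $\sigma\varpi$ generate the distinct primes of $\OO_{L,S_0}$ above $p$. At each of these primes, the pair of valuations of $t$ and $1-t$ is $(e,0)$, $(0,e)$ or $(-e,-e)$ for some $e\geq0$. Hence there are $u,u'\in\Gamma$, integers $e_\sigma\geq0$, and a partition of the embeddings into three possibly empty sets $I_1,I_2,I_3$, such that $t=uA_1/A_3$ and
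\begin{equation}\label{eq:three}
 uA_1+u'A_2=A_3,\qquad\text{where } A_k:=\prod_{\sigma\in I_k}(\sigma\varpi)^{e_\sigma}.
\end{equation}
Let $m$ be the greatest common divisor of $\lambda$ and all the $e_\sigma$.

Suppose that $m\geq4$. Then $t$ comes from an $L$-rational point on the curve $uX^m+u'Y^m=1$, of genus at least $3$. Here $m$ divides $\lambda$, and $u,u'$ may be taken from a set of representatives of $\Gamma/\Gamma^m$. By Faltings' theorem, there are finitely many such $t$. As $t$ determines $p$, this case accounts for finitely many primes.

Now suppose that $m\leq3$. Let $\Omega_M$ be the set of classes $\varpi\in(\OO_M/D)^*$ that satisfy \eqref{eq:three} modulo $D$ for some choice of $u$, $u'$, $(I_k)$ and $(e_\sigma)$ with $m\leq3$. Only the classes of $u,u'$ modulo $\Gamma^\lambda$ and of the $e_\sigma$ modulo $\lambda$ matter, so there are at most $3^d\lambda^{2s+d}$ choices.

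Fix one choice, and fix a prime of $L$ above each $\ell\in\cL$. If $\varpi$ is uniformly distributed in $(\OO_M/D)^*$, then the residues of the $\sigma\varpi$ at these primes are independent and uniformly distributed, since each $\ell$ splits completely. For a given $\ell$, the residues of $A_1,A_2,A_3$ are therefore independent and uniformly distributed on three subgroups of $\F_\ell^*$. The product of these subgroups has index at most $m\leq3$, so one of them has order at least $((\ell-1)/3)^{1/3}\geq\ell^{1/6}$. In \eqref{eq:three}, any two of the $A_k$ determine the third. So the congruence at $\ell$ has probability at most $\ell^{-1/6}$. It follows that
\[
 \frac{\#\Omega_M}{\#(\OO_M/D)^*}\leq3^d\lambda^{2s+d}D^{-1/6}\leq3^dD^{-1/12}.
\]

The set $\Omega_M$ is stable under multiplication by $\OO_{M,S_0}^*$, since this only changes $u$ and $u'$. The quotient of $(\OO_M/D)^*$ by the image of $\OO_{M,S_0}^*$ is a quotient of the ray class group modulo $D$. By the Chebotarev density theorem, the generators of the prime ideals of $M$, ordered by norm, are equidistributed in it. Summing over the subfields $M$, we find that $\cE(L,S_0)$ has upper density $O_L(D^{-1/12})$. Since $D$ can be arbitrarily large, the proposition follows.
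\end{proof}

\begin{theorem}\label{thm:zero}
Every set of primes of positive upper density contains an infinite subset $S$ with the following property. Let $C$ be a curve over a number field $K$, and let $f\in K(C)$ be nonconstant. If $C$ has positive genus, or if $f$ has at least three distinct poles over $\overline{\Q}$, then $C(f,S)$ is finite.
\end{theorem}

\begin{proof}
Let $S'$ be the intersection of the given set with the set of Theorem \ref{thm:main}. It has positive upper density. Let $L_1\subset L_2\subset\cdots$ be number fields with union $\overline{\Q}$. Choose $p_1\in S'$. Given $p_n$, let $\Pi_n$ be the set of all primes up to $p_n$, and use Proposition \ref{prop:oneprime} to choose $p_{n+1}>p_n$ in $S'\setminus\cE(L_n,\Pi_n)$. Put $S:=\{p_1,p_2,\dots\}$.

Curves of positive genus are covered by Theorem \ref{thm:main}, so let $C$ have genus zero. For some $n$, the field $L_n$ contains $K$, and $C$ has a coordinate $t$ over $L_n$ which takes the values $0$, $1$ and $\infty$ at three poles of $f$. Spreading out as in Lemma \ref{lem:reduce} and increasing $n$, we may assume that $t(P)$ and $1-t(P)$ are units of $\OO_{L_n,S\cup\Pi_n}$ for all $P\in C(f,S)$.

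Suppose that they are not both units of $\OO_{L_n,\Pi_n}$. The largest prime above which one of them is not a unit is then $p_{k+1}$ for some $k\geq n$. This gives $p_{k+1}\in\cE(L_k,\Pi_k)$, contrary to its choice. So $t(P)$ solves the unit equation in $\OO_{L_n,\Pi_n}$, which has finitely many solutions.
\end{proof}

\section{The Approximation and Counting Theorems}\label{sec:tools}

We state here the three general theorems used in Sections \ref{sec:key} and \ref{sec:positive}. The first is a weak form of the quantitative Roth theorem over a number field; see \cite{Gro} and \cite[Section 6.5]{BG}. The explicit bounds given there grow much more slowly with $n$.

\begin{theorem}\label{thm:roth}
For each number field $L$ there is a constant $c$ with the following property. Let $v$ be a place of $L$, and let $\alpha\in L_v$ be algebraic of degree at most $n$ over $L$. Then at most $cn$ elements $\xi\in L$ satisfy
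\[
 -\log\|\xi-\alpha\|_v\geq3h(\xi)\quad\text{and}\quad h(\xi)\geq e^{cn}\big(1+h(\alpha)\big).
\]
\end{theorem}

The second combines the lower bounds for linear forms in logarithms of Matveev \cite{Mat} and Yu \cite{Yu}; see \cite[Section 3.2]{EG}.

\begin{theorem}\label{thm:baker}
For each number field $L$ there is a constant $c$ with the following property. Let $\alpha_1,\dots,\alpha_n\in L^*$, let $B\geq3$, and let $b_1,\dots,b_n$ be integers with $|b_i|\leq B$ and $\prod_i\alpha_i^{b_i}\neq1$. Then for every place $v$ of $L$,
\[
 -\log\Big\|1-\prod_i\alpha_i^{b_i}\Big\|_v\leq c^nN(v)\,(\log B)\prod_i\max\{1,h(\alpha_i)\}.
\]
\end{theorem}

The third is the form of the Pila--Wilkie theorem \cite{PW} proved by Habegger and Pila \cite[Corollary 7.2]{HP}, applied to the o-minimal structure $\R_{\mathrm{an},\exp}$.

\begin{theorem}\label{thm:HP}
Let $Z\subset\R^2\times\R^N\times\R^2$ be definable in $\R_{\mathrm{an},\exp}$, with fibres $Z_g$ over the first factor, and let $\varepsilon>0$. There is a constant $c$ such that the following holds for all $g\in\R^2$ and $H\geq1$. Consider the points $(y,w)\in Z_g$ for which the coordinates of $y$ are rational, with numerators and denominators at most $H$ in absolute value. If more than $cH^\varepsilon$ values of $w$ occur among them, then there is a continuous definable path $(y,w):[0,1]\to Z_g$ on which $y$ is semialgebraic and $w$ is nonconstant.
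\end{theorem}

\end{document}
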